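\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ad}{ad}

\title[K\"unneth implies Lefschetz]{The K\"unneth standard conjecture implies the Lefschetz standard conjecture}
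\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the K\"unneth standard conjecture implies the Lefschetz standard conjecture. Over the complex numbers it is therefore equivalent to the whole set of Grothendieck's standard conjectures. This comes from a more precise result, valid in every characteristic: a variety $X$ satisfies the Lefschetz standard conjecture if and only if the projector onto the even cohomology of a generic hypersurface of large degree in $X\times X$ is algebraic. As applications, the K\"unneth conjecture implies the Hodge conjecture for abelian varieties, and the $p$-adic variational Hodge conjecture implies the standard conjectures in characteristic zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Grothendieck's standard conjectures assert that certain operators on the cohomology of a smooth projective variety come from algebraic cycles \cite{Gro69,Kle68,Kle94}. Since their formulation they have been arranged in a hierarchy, with the conjecture of Lefschetz type above the conjecture of K\"unneth type. The purpose of this paper is to show that the two are equivalent.

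For this introduction, let $X$ be a smooth complex projective variety of dimension $d$, with an ample class $L$. The \emph{Lefschetz standard conjecture} asks for algebraic correspondences inverting the isomorphisms
\begin{equation}\label{HL}
L^{d-i}\colon H^i(X)\xrightarrow{\ \sim\ } H^{2d-i}(X),\qquad i<d.
\end{equation}
It implies the \emph{K\"unneth standard conjecture}, which says that the projector onto each $H^i(X)$ is algebraic. This in turn implies the \emph{sign conjecture}, which asks only for the projector onto the even cohomology.

Our starting point is the work of Ancona, Cavicchi, Laterveer and Sacc\`a \cite{ACLS}, who ask how the Lefschetz standard conjecture behaves in a fibration. They single out the main obstacle: correspondences on the fibers control a relatively ample class, but there is no apparent way for them to invert a class pulled back from the base. For a Lagrangian fibration they get around it by exchanging the two classes, following Voisin \cite{Voi22}. We ask whether, for an arbitrary variety, fiberwise information on some auxiliary fibration is enough, even if that information consists only of K\"unneth projectors. There are three difficulties.
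\begin{enumerate}
\item Projectors preserve the degree and $L$ raises it. No expression in these operators lowers the degree, as an inverse of \eqref{HL} must.
\item Knowing how to divide by $L$ below the middle degree is not enough, since the maps \eqref{HL} cross the middle degree.
\item The sign conjecture does not separate $H^i(X)$ from $H^{2d-i}(X)$.
\end{enumerate}
We deal with them as follows.
\begin{enumerate}
\item The universal hyperplane section of a variety $Z$ is fibered over the linear system, and it is also a projective bundle over $Z$. Comparing the two structures, one finds that a K\"unneth projector of the generic hyperplane section $W$, outside the middle degree, is the restriction of a cycle on $Z\times Z$. As $\dim Z=\dim W+1$, this cycle lowers the degree by two. It divides by the hyperplane class up to the middle degree.
\item We take $Z=X\times X$. The commutation relation between $L$ and the Lefschetz operator $\Lambda$ expresses $\Lambda$, up to signs, as the result of one such division, applied to a combination of the K\"unneth projectors of $X$.
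\item The division is algebraic, so it preserves numerically trivial classes. This allows us to lift an $\sltwo$-triple from the algebra of correspondences modulo numerical equivalence, which is semisimple.
\end{enumerate}
The outcome is the following criterion.

\begin{theorem}\label{intro1}
Let $X$ be a smooth complex projective variety of positive dimension, let $L$ be a sufficiently high power of an ample line bundle, and let $W\subset X\times X$ be a very general member of $|L\boxtimes L|$. The following are equivalent:
\begin{enumerate}
\item The Lefschetz standard conjecture holds for $X$.
\item The K\"unneth standard conjecture holds for $W$.
\item The sign conjecture holds for $W$.
\end{enumerate}
\end{theorem}

Letting $X$ vary, we obtain our main conclusion.

\begin{theorem}\label{intro2}
The following statements, each taken for all smooth complex projective varieties, are equivalent:
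\begin{enumerate}
\item The sign conjecture.
\item The K\"unneth standard conjecture.
\item The Lefschetz standard conjecture.
\item Homological and numerical equivalence coincide.
\end{enumerate}
\end{theorem}

We make some comments on the consequences and the limits of these results.

By Theorem \ref{intro2} and the work of Andr\'e \cite{And96}, the sign conjecture implies the variational Hodge conjecture, and the Hodge conjecture for all products of abelian varieties, K3 surfaces and hyper-K\"ahler varieties of the known deformation types (Corollary \ref{hodge}). Likewise, the existence of Chow--K\"unneth decompositions, which is the first of Murre's conjectures \cite{Mur93}, already implies all the standard conjectures over $\bC$. The implication also works degree by degree. For instance, the sign conjecture for fivefolds implies the Lefschetz standard conjecture in degree two in every dimension (Corollary \ref{degree}).

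Theorem \ref{intro1} holds in any characteristic, with $W$ the generic member of the linear system. Over finite fields the K\"unneth conjecture is a theorem of Katz and Messing \cite{KM74}. We do \emph{not} obtain the Lefschetz standard conjecture there, because $W$ is defined over a function field. We show that it is equivalent to a uniform version of their theorem (Corollary \ref{bounded}). We also show that it follows from the variational Tate conjecture in characteristic $p$, and from the $p$-adic variational Hodge conjecture in characteristic zero (Corollaries \ref{charp} and \ref{padic}). All these results are implications between conjectures; we do not prove the standard conjectures for any new variety.

We finish with a word on earlier work. In Theorem \ref{intro2}, the implications $(4)\Leftrightarrow(3)\Rightarrow(2)\Rightarrow(1)$ are classical \cite{Kle68}, and the new one is $(1)\Rightarrow(3)$. To our knowledge, even $(2)\Rightarrow(3)$ was available only under further conjectures such as conservativity (cf.\ \cite{Ayo17}). Beilinson derived the standard conjectures in characteristic zero from the existence of a motivic $t$-structure \cite{Bei12}. Progress on particular varieties has relied on special geometry; for hyper-K\"ahler varieties see \cite{CM13,Voi22,ACLS} and, more recently, \cite[Theorem 6.1]{HS26}. Two of our tools are borrowed. The description of cycles on the square of a generic hypersurface comes from Voisin's method of spreading cycles \cite{Voi13} and from the work of Fu, Laterveer and Vial on the Franchetta property \cite{FLV19}. The use of the radical of the algebra of correspondences goes back to Jannsen \cite{Jan92}, and the study of the standard conjectures through graded algebras to Smirnov \cite{Smi97}.

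\subsection*{Organization of the paper}
Section \ref{S:conv} fixes notation. Section \ref{S:main} recalls the conjectures and states the main result, Theorem \ref{main}. In Section \ref{S:generic} we study correspondences on a generic hyperplane section and construct the division operator. Section \ref{S:kunneth} proves that K\"unneth implies Lefschetz, by an explicit formula. Section \ref{S:sign} treats the sign conjecture and completes the proofs of the theorems. The applications are in Section \ref{S:app}.

\section{Conventions}\label{S:conv}

\begin{enumerate}
\item \textbf{Varieties.} The base field $k$ is algebraically closed, of any characteristic. Unless stated otherwise, varieties are smooth, projective and geometrically connected. For a variety over a non-closed field, the cohomology and the conjectures are those of its base change to an algebraic closure.

\item \textbf{Cohomology.} We write $H^*(X)$ for $\ell$-adic cohomology, with $\ell$ invertible in $k$, and we omit Tate twists from the notation. The weak and hard Lefschetz theorems hold \cite{Del80}. A line bundle, its first Chern class and the cup product with that class are denoted by the same letter.

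\item \textbf{Algebraic classes.} Chow groups have rational coefficients, and a cohomology class is \emph{algebraic} if it comes from such a Chow group. Extending the algebraically closed base field does not change the algebraic classes, since cycles can be spread out and specialized. Over $\bC$, the comparison theorem shows that the conjectures below are equivalent to their versions for singular cohomology.

\item \textbf{Correspondences.} Let $d=\dim X$ and let $r$ be even. We identify $H^{2d+r}(X\times X)$ with the space $E_r$ of endomorphisms of $H^*(X)$ of degree $r$. We use the following standard rules \cite[\S1.3]{Kle68}. For a divisor class $L$ and $f\in E_r$,
\begin{equation}\label{anticomm}
(L\otimes1+1\otimes L)\cup f=Lf+fL .
\end{equation}
For $f\in E_r$ and $g\in E_{-r}$, the intersection number is given by the trace formula
\begin{equation}\label{trace}
\langle f,{}^tg\rangle=\sum_i(-1)^i\tr\bigl(fg\mid H^i(X)\bigr).
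\end{equation}
For a morphism $\iota\colon W\to Z$ and a cycle $\Gamma$ on $Z\times Z$, the cycle $(\iota\times\iota)^*\Gamma$ acts on $H^*(W)$ as $\iota^*\Gamma\iota_*$.

\item \textbf{Operators.} Let $\pi^i=\pi^i_X$ be the projector onto $H^i(X)$, and set
\[
\sigma_X=\sum_i(-1)^i\pi^i,\qquad h=\sum_i(i-d)\pi^i .
\]
For $L$ ample, hard Lefschetz gives a unique $\Lambda\in E_{-2}$ such that $(L,h,\Lambda)$ is an $\sltwo$-triple:
\[
[h,L]=2L,\qquad[h,\Lambda]=-2\Lambda,\qquad[L,\Lambda]=h.
\]
We allow $(0,0,0)$ as an $\sltwo$-triple.
\end{enumerate}

\section{Statement of the main result}\label{S:main}

We first name the conjectures and the varieties involved.

\begin{definition}
Let $X$ be a variety of dimension $d$ and $L$ an ample class.
\begin{enumerate}
\item $S(X)$ is the statement that $\sigma_X$ is algebraic.
\item $C(X)$ is the statement that all the $\pi^i_X$ are algebraic.
\item For $i<d$, $B_i(X,L)$ is the statement that some algebraic correspondence acts on $H^{2d-i}(X)$ as the inverse of \eqref{HL}. Nothing is required in other degrees.
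\item $B(X)$ is the statement that $B_i(X,L)$ holds for all $i<d$.
\end{enumerate}
\end{definition}

\begin{remark}\label{classical}
The following facts are proved in \cite[\S\S2--3]{Kle68} and \cite[\S\S4--5]{Kle94}. The statement $B(X)$ does not depend on $L$, and it implies $C(X)$. It is stable under products and passes to smooth hyperplane sections. Over $\bC$, it holds for all varieties if and only if homological and numerical equivalence agree on all varieties.
\end{remark}

\begin{definition}\label{generic}
Let $Z$ be a variety of dimension $n\geq2$ and $M$ a very ample line bundle. Let $P=|M|$, let $\cW\subset Z\times P$ be the universal divisor, and let $K=k(P)$. The \emph{generic hyperplane section} $\iota\colon W\hookrightarrow Z_K$ is the generic fiber of $\cW\to P$. By Bertini's theorem it is a variety over $K$. Its \emph{vanishing cohomology} is the kernel of $\iota_*\colon H^{n-1}(W)\to H^{n+1}(Z)$. We call $M$ \emph{admissible} if the vanishing cohomology is non-zero.
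\end{definition}

\begin{remark}\label{admissible}
If $M$ is ample, then $M^{\otimes m}$ is admissible for all large $m$. Indeed, the Euler characteristic of a smooth member of $|M^{\otimes m}|$ is $\int_Z mM\,c(T_Z)/(1+mM)$, a polynomial in $m$ of degree $n$. If the vanishing cohomology is zero, then weak Lefschetz bounds all the Betti numbers of this member in terms of those of $Z$.
\end{remark}

\begin{theorem}\label{main}
Let $X$ be a variety of dimension $d\geq1$ over $k$. Let $L$ be a very ample line bundle such that $L\boxtimes L$ is admissible, and let $W$ be the generic hyperplane section of $X\times X$ for $L\boxtimes L$. Then
\[
B(X)\iff C(W)\iff S(W).
\]
\end{theorem}

The proof is completed in Section \ref{S:sign}. It will produce $\Lambda$ as a combination of cycles, with coefficients that are not a priori rational. The next lemma, a variant of an argument in \cite[\S2]{Kle68}, shows that this suffices.

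\begin{lemma}\label{rational}
If $\Lambda$ is a $\overline{\bQ}_\ell$-linear combination of algebraic correspondences, then $B(X)$ holds.
\end{lemma}

\begin{proof}
For $i<d$, the operator $\Lambda^{d-i}$ maps $H^{2d-i}(X)$ bijectively onto $H^i(X)$. Write it as $\sum t_j\gamma_j$, with $\gamma_j$ algebraic of degree $2i-2d$. The determinant of $\sum t_j\gamma_j\colon H^{2d-i}(X)\to H^i(X)$ is a non-zero polynomial in the $t_j$, so it is non-zero at some rational point. Hence some algebraic correspondence $\nu_i$ induces a bijection $H^{2d-i}(X)\to H^i(X)$.

We prove by induction on $i$ that $B_i(X,L)$ holds and that $\pi^i$ and $\pi^{2d-i}$ are algebraic. By the induction hypothesis, $e=\pi^i+\dots+\pi^{2d-i}$ is algebraic. The algebraic correspondence $v=\nu_i\,e\,L^{d-i}e$ is bijective on $H^i(X)$ and zero in the other degrees. By \eqref{trace} its powers have rational traces, so its characteristic polynomial on $H^i(X)$ is rational. By Cayley--Hamilton there is $Q\in\bQ[T]$ with $Q(v)v=\pi^i$. Thus $\pi^i$ and its transpose $\pi^{2d-i}$ are algebraic, and $Q(v)\nu_i$ inverts \eqref{HL}.
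\end{proof}

\section{Generic hyperplane sections: from relative to absolute}\label{S:generic}

In this section $Z$, $M$, $P$, $K$ and $\iota\colon W\hookrightarrow Z_K$ are as in Definition \ref{generic}, and $n=\dim Z$. We show how a correspondence on $W$ gives one on $Z$, and apply this to the projector provided by the sign conjecture.

The first lemma is the spreading argument of \cite{Voi13,FLV19}. Note that it assumes nothing on the Chow groups of $Z$.

\begin{lemma}\label{franchetta}
Let $c\leq n-1$ and $\gamma\in\CH^c(W\times_KW)$. There are $\Gamma\in\CH^c(Z\times Z)$ and $a\in\bQ$ such that
\[
\gamma=(\iota\times\iota)^*\Gamma_K+a\,\Delta_W,
\]
with $a=0$ if $c<n-1$.
\end{lemma}

\begin{proof}
Let $U=(Z\times Z)\smallsetminus\Delta_Z$, and let $\mathcal U\subset\cW\times_P\cW$ be its preimage. As $M$ is very ample, two distinct points impose independent conditions on $P$. So $\mathcal U$ is a projective subbundle of $U\times P$ over $U$. By the projective bundle formula, $\CH^*(\mathcal U)$ is generated over $\CH^*(U)$ by the powers of the hyperplane class of $P$.

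The generic fiber of $\mathcal U\to P$ is $(W\times_KW)\smallsetminus\Delta_W$. Restriction to it is surjective on Chow groups and kills the hyperplane class of $P$. The restriction $\CH^c(Z\times Z)\to\CH^c(U)$ is surjective as well. Hence there is $\Gamma\in\CH^c(Z\times Z)$ such that $\gamma-(\iota\times\iota)^*\Gamma_K$ vanishes on the complement of $\Delta_W$. By the localization sequence this difference is supported on $\Delta_W$, which is irreducible of codimension $n-1$.
\end{proof}

\begin{remark}\label{descent}
The conjectures for $W$ provide cycles over $\overline K$, and these can be replaced by cycles over $K$. Indeed, such a cycle is defined over a finite extension $K'$ of $K$. Push it forward to $W\times_KW$ and divide by $[K':K]$. The new class is the average of the Galois conjugates of the old one. The Galois action commutes with the grading and with $M$. So if the old cycle induces $\sigma_W$, or inverts a power of $M$ in some degree, the new one does too.
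\end{remark}

\begin{proposition}\label{division}
Assume that $M$ is admissible and that $S(W)$ holds. Then there is a cycle $\Gamma\in\CH^{n-1}(Z\times Z)$, acting on $H^*(Z)$ with degree $-2$, such that:
\begin{enumerate}
\item $\Gamma(M\cup\alpha)=\alpha$ for all $\alpha\in H^{n-2}(Z)$;
\item $M\cup\Gamma(\beta)=\beta$ for all $\beta\in H^{n+2}(Z)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $p=\frac12(\id+(-1)^n\sigma_W)$. This is the projector onto the degrees congruent to $n$ modulo $2$. By Remark \ref{descent} it is induced by an element of $\CH^{n-1}(W\times_KW)$. Lemma \ref{franchetta} gives $\Gamma$ and $a$ with
\[
p=\iota^*\Gamma\iota_*+a\cdot\id\qquad\text{on }H^*(W).
\]
A non-zero vanishing class is killed by $\iota_*$. It has degree $n-1$, so it is killed by $p$ too. Therefore $a=0$, and $\iota^*\Gamma\iota_*$ is the identity on $H^{n-2}(W)$ and on $H^n(W)$.

Recall that $\iota_*\iota^*=M$. For $\alpha\in H^{n-2}(Z)$ we get
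\[
\iota^*\Gamma(M\cup\alpha)=(\iota^*\Gamma\iota_*)(\iota^*\alpha)=\iota^*\alpha .
\]
By weak Lefschetz $\iota^*$ is injective on $H^{n-2}(Z)$, which proves (1). Dually, $\iota_*\colon H^n(W)\to H^{n+2}(Z)$ is surjective. Writing $\beta=\iota_*\beta'$, we get
\[
M\cup\Gamma(\beta)=\iota_*(\iota^*\Gamma\iota_*)(\beta')=\beta,
\]
which proves (2).
\end{proof}

\section{From K\"unneth to Lefschetz}\label{S:kunneth}

In this section and the next, $X$, $L$ and $W$ are as in Theorem \ref{main}. We apply Section \ref{S:generic} to $Z=X\times X$ and $M=L\boxtimes L$, so that $n=2d$.

Assume $S(W)$, and let $\Gamma$ be given by Proposition \ref{division}. It acts on $H^*(X\times X)$, so it defines linear maps $\Gamma\colon E_r\to E_{r-2}$. These maps send algebraic correspondences to algebraic correspondences. By \eqref{anticomm}, the two properties of $\Gamma$ read
\begin{align}
\Gamma(Lf+fL)&=f\qquad\text{for }f\in E_{-2},\label{left}\\
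L\,\Gamma(g)+\Gamma(g)\,L&=g\qquad\text{for }g\in E_{2}.\label{right}
\end{align}

\begin{lemma}\label{dominate}
The statement $C(W)$ implies $C(X)$, and $S(W)$ implies $S(X)$.
\end{lemma}

\begin{proof}
Let $q\colon W\to X_K$ be the first projection and let $\delta=\int_XL^d>0$. The class $q_*(\iota^*M^{d-1})\in H^0(X)$ is the direct image of $M^d$ under the first projection of $X\times X$, so it equals $\delta$. By the projection formula,
\[
\pi^i_X=\delta^{-1}\,q_*\circ(\iota^*M)^{d-1}\circ\pi^i_W\circ q^*
\]
for every $i$. The alternating sum gives the same formula for $\sigma_X$ in terms of $\sigma_W$. Finally, a class on $X\times X$ which is algebraic over $\overline K$ is algebraic over $k$.
\end{proof}

\begin{proposition}\label{CtoB}
The statement $C(W)$ implies $B(X)$.
\end{proposition}

\begin{proof}
By Lemma \ref{dominate}, the operators $h$ and
\[
u=\sum_i(-1)^{\lfloor i/2\rfloor}\pi^i_X
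\]
are algebraic. We have $u^2=\id$ and $uL=-Lu$. Hence
\[
L(\Lambda u)+(\Lambda u)L=(L\Lambda-\Lambda L)u=hu .
\]
As $C(W)$ implies $S(W)$, we can apply \eqref{left} to $f=\Lambda u$. We obtain
\[
\Lambda=\Gamma(hu)\circ u .
\]
The right-hand side is algebraic, and Lemma \ref{rational} concludes.
\end{proof}

\begin{remark}
Let $k=\bC$. In \cite[Proposition 4.3]{ACLS} the relative Lefschetz standard conjecture is split into two parts: a decomposition of the relative motive by perverse degree, and isomorphisms between the summands of opposite degrees. For the morphism $\cW\to P$, the first part restricts to a K\"unneth decomposition of the generic fiber. By Proposition \ref{CtoB}, this part alone gives the absolute Lefschetz standard conjecture for $X$.
\end{remark}

\section{The sign conjecture and the end of the proof}\label{S:sign}

If only $S(W)$ is assumed, the operators $h$ and $u$ of the previous section are not known to be algebraic. We will find substitutes modulo numerical equivalence, and lift them with the help of \eqref{right}.

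Let $F=\overline{\bQ}_\ell$. Let $A_r\subset E_r\otimes F$ be the $F$-span of the algebraic correspondences of degree $r$. Then $A=\bigoplus_rA_r$ is a finite-dimensional graded algebra acting on $H^*(X)\otimes F$. Writing $\tr$ for the ordinary trace on this space, we set
\[
R=\{a\in A:\ \tr(ab)=0\text{ for all }b\in A\}.
\]
This is a graded two-sided ideal, with homogeneous parts $R_r$. Its elements are nilpotent, since all their positive powers have trace zero. Conversely, it contains every nilpotent ideal. So $R$ is the Jacobson radical of $A$: it is nilpotent, and $A/R$ is a product of matrix algebras.

\begin{lemma}\label{radical}
Assume $S(W)$. Then every $r\in R_2$ is of the form $Ls+sL$ with $s\in R_0$.
\end{lemma}

\begin{proof}
By Lemma \ref{dominate}, $\sigma_X$ is an invertible element of $A$. The right-hand side of \eqref{trace} is $\tr(fg\sigma_X)$, and both $g\mapsto g\sigma_X$ and $g\mapsto{}^tg$ are degree-preserving bijections of $A$. Therefore, as in \cite{Jan92}, $R$ is the space of numerically trivial classes:
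\[
R_m=\{a\in A_m:\ \langle a,b\rangle=0\text{ for all }b\in A_{-m}\}.
\]
Let $r\in R_2$ and put $s=\Gamma(r)\in A_0$. Then $Ls+sL=r$ by \eqref{right}. For $b\in A_0$, the class ${}^t\Gamma(b)$ lies in $A_{-2}$, so
\[
\langle s,b\rangle=\langle r,{}^t\Gamma(b)\rangle=0 .
\]
Hence $s\in R_0$.
\end{proof}

The remaining step is purely algebraic.

\begin{proposition}\label{lifting}
Assume that every element of $R_2$ is of the form $Ls+sL$ with $s\in R_0$. Then $\Lambda\in A$.
\end{proposition}

\begin{proof}
Call an $\sltwo$-triple \emph{graded} if its members have degrees $2$, $0$ and $-2$. We grade $\sltwo$ in the same way.

\smallskip
\emph{Step 1: the image $\bar L$ of $L$ in $A/R$ belongs to a graded triple.}
The element $\bar L$ is nilpotent, because it has positive degree. By the Jordan normal form it belongs to a triple $(\bar L,x,y)$ in $A/R$. The homogeneous components $x_0$ and $y_{-2}$ satisfy
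\[
[x_0,\bar L]=2\bar L,\qquad x_0=[\bar L,y_{-2}].
\]
Morozov's lemma \cite[VIII, \S11, no.~2]{Bou} says that these two relations imply the existence of a triple $(\bar L,x_0,y')$. Replacing $y'$ by its component of degree $-2$, we get a graded triple.

\smallskip
\emph{Step 2: this triple lifts to a graded triple $(L',h',\Lambda')$ in $A$.}
Let $m\geq1$, and suppose that it has been lifted to a graded homomorphism $\sltwo\to A/R^m$. Choose a graded linear lift $\rho\colon\sltwo\to A/R^{m+1}$. Then
\[
(\xi,\eta)\longmapsto[\rho(\xi),\rho(\eta)]-\rho([\xi,\eta])
\]
is a $2$-cocycle with values in the finite-dimensional $\sltwo$-module $R^m/R^{m+1}$. By Whitehead's lemma it is the coboundary of a $1$-cochain. The cocycle and the coboundary map respect the gradings, so we may take this cochain to be graded. Subtracting it from $\rho$ gives a graded homomorphism to $A/R^{m+1}$. As $R$ is nilpotent, the process ends. Note that $L'\in L+R_2$, but $L'$ may differ from $L$.

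\smallskip
\emph{Step 3: we have $[L,R_0]=R_2$.}
The operator $h'$ is diagonalizable with integer eigenvalues. Let $u'$ act by $(-1)^{\lfloor j/2\rfloor}$ on its eigenspace of eigenvalue $j$. Then $u'$ is a polynomial in $h'$, so it lies in $A_0$. It satisfies $u'^2=\id$ and $L'u'+u'L'=0$. Thus $Lu'+u'L\in R_2$, and by assumption this element equals $Ls'+s'L$ for some $s'\in R_0$. Put $w=u'-s'$. Then $w$ is invertible in $A_0$, and $wL=-Lw$.

Now let $r\in R_2$, and write $rw=Ls+sL$ with $s\in R_0$. Then $sw^{-1}\in R_0$, and
\[
[L,sw^{-1}]=(Ls+sL)w^{-1}=r .
\]

\smallskip
\emph{Step 4: $L$ and $L'$ are conjugate.}
The unipotent algebraic group $G=1+R_0$ acts by conjugation on the affine space $L+R_2$. By Step 3, the orbit map of $L$ has surjective differential, so the orbit of $L$ is dense. The orbits of a unipotent group on an affine variety are closed \cite[Proposition 4.10]{Bor91}. Hence the action is transitive, and $L=gL'g^{-1}$ for some $g\in G$.

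\smallskip
\emph{Step 5: conclusion.}
The element $\Lambda''=g\Lambda'g^{-1}$ lies in $A_{-2}$, and
\[
(\ad L)^2\Lambda''=-2L=(\ad L)^2\Lambda .
\]
The triple $(L,h,\Lambda)$ makes $\End(H^*(X))$ a finite-dimensional $\sltwo$-module, whose space of weight $-2$ is $E_{-2}$. So $(\ad L)^2$ is injective on $E_{-2}\otimes F$, and $\Lambda=\Lambda''$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Remark \ref{classical}, $B(X)$ implies in turn $B(X\times X)$, $B(W)$ and $C(W)$. Clearly $C(W)$ implies $S(W)$. If $S(W)$ holds, then $\Lambda\in A$ by Lemma \ref{radical} and Proposition \ref{lifting}, and Lemma \ref{rational} gives $B(X)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{intro1} and \ref{intro2}]
Choose a countable algebraically closed field $k\subset\bC$ over which $X$ and $L$ are defined. A very general point of $P(\bC)$ lies over the generic point of the $k$-scheme $P$. The corresponding hypersurface is a base change of the generic hyperplane section. So Theorem \ref{intro1} follows from Theorem \ref{main} and Remark \ref{admissible}. It gives $(1)\Rightarrow(3)$ in Theorem \ref{intro2}. The implication $(2)\Rightarrow(1)$ is clear, and the others are in Remark \ref{classical}.
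\end{proof}

\section{Applications}\label{S:app}

The section has three parts. We first refine the main result degree by degree, then derive cases of the Hodge conjecture from the sign conjecture, and finally combine the main result with the theorem of Katz and Messing.

\subsection{The Lefschetz standard conjecture in a fixed degree}

\begin{corollary}\label{degree}
Fix $i\geq0$ and a characteristic. Assume the sign conjecture for varieties of dimension $2i+1$ over all algebraically closed fields of that characteristic. Then $B_i(X,L)$ holds for all varieties $X$ of dimension $d>i$ over such fields and all ample $L$.
\end{corollary}

\begin{proof}
We argue by induction on $d$. If $d=i+1$, the variety $W$ of Theorem \ref{main} has dimension $2i+1$, so $B(X)$ holds.

Let $d\geq i+2$. We may assume that $L$ is very ample. Let $\iota\colon Y\hookrightarrow X_K$ be the generic hyperplane section of $X$. By induction and Remark \ref{descent}, some $\theta\in\CH^i(Y\times_KY)$ inverts $L^{d-1-i}$ on $H^i(Y)$. As $i<d-1$, Lemma \ref{franchetta} gives $\Theta\in\CH^i(X\times X)$ such that $\theta$ acts as $\iota^*\Theta\iota_*$. For $\alpha\in H^i(X)$ we find
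\[
\iota^*\Theta(L^{d-i}\alpha)=\theta(L^{d-1-i}\iota^*\alpha)=\iota^*\alpha .
\]
By weak Lefschetz, $\Theta(L^{d-i}\alpha)=\alpha$.
\end{proof}

In characteristic zero it is enough to make the assumption over $\bC$, since every variety is defined over a finitely generated field.

\subsection{Hodge classes}

\begin{corollary}\label{hodge}
Assume the sign conjecture for all complex varieties. Then:
\begin{enumerate}
\item Let $f$ be a smooth projective morphism to a reduced connected scheme of finite type over $\bC$. A global section of $R^{2j}f_*\bQ$ which is algebraic on one fiber is algebraic on all fibers.
\item The Hodge conjecture holds for every finite product of abelian varieties, projective K3 surfaces, and projective hyper-K\"ahler varieties of $\mathrm{K3}^{[m]}$, generalized Kummer, OG6 or OG10 type. In particular, their Kuga--Satake correspondences are algebraic.
\end{enumerate}
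\end{corollary}

\begin{proof}
By Theorem \ref{intro2} the Lefschetz standard conjecture holds over $\bC$, so Andr\'e's motivated classes are algebraic \cite[\S2.1]{And96}. Statement (1) holds for motivated classes by \cite[Th\'eor\`eme 0.5]{And96}.

Hodge classes on abelian varieties are motivated \cite[Th\'eor\`eme 0.6.2]{And96}. The same is then true for every object of the tensor category of Andr\'e motives that abelian varieties generate. This category contains the motives of projective K3 surfaces \cite[\S7]{And96} and of the hyper-K\"ahler varieties in the list \cite{FFZ21}. This proves (2).
\end{proof}

\subsection{Deforming the projectors of Katz and Messing}

Katz and Messing proved that, for a variety over a finite field, the K\"unneth projectors in $\ell$-adic and crystalline cohomology are rational polynomials in the graph of Frobenius \cite{KM74}. In particular $C(X)$ holds for every variety over $\overline{\bF}_p$. By the next statement, all that separates this from the Lefschetz standard conjecture over $\overline{\bF}_p$ is a bound on the cycles used.

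\begin{corollary}\label{bounded}
In the situation of Theorem \ref{main}, $B(X)$ holds if and only if there are an integer $D$ and a Zariski dense set of points $t\in P(k)$ with the following property: the hypersurface $W_t$ is smooth, and $\sigma_{W_t}$ is a rational combination of the classes of at most $D$ integral subschemes of $W_t\times W_t$, each of degree at most $D$ with respect to $M\boxtimes M$.
\end{corollary}

\begin{proof}
If $B(X)$ holds, spread out a cycle inducing $\sigma_W$ over an open subset of $P$.

Conversely, integral subschemes of bounded degree in a projective space have finitely many Hilbert polynomials \cite[\S2]{Gro61}. So the tuples of subschemes in the statement are parametrized by finitely many fiber products of relative Hilbert schemes, of finite type over the open set of smooth members in $P$. Stratify these into finitely many smooth connected locally closed subsets. By density, some stratum $T$ dominates $P$ and contains one of the given tuples.

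Over $T$, the classes of the universal subschemes and the operators $\sigma_{W_t}$ are global sections of one lisse sheaf. A linear relation between them at one point therefore holds at the geometric generic point of $T$. This gives $S(W)$, and Theorem \ref{main} gives $B(X)$.
\end{proof}

The hypothesis of the next corollary is a weak form of the $\ell$-adic variational Tate conjecture, in which algebraicity would be assumed on a single fiber. See \cite{Mor19} for the crystalline version of that conjecture.

\begin{corollary}\label{charp}
Assume the following for every smooth projective morphism $f$ to a smooth connected scheme $T$ of finite type over $\overline{\bF}_p$: a global section of $R^{2j}f_*\bQ_\ell$ which is algebraic on every closed fiber is algebraic on the geometric generic fiber. Then the Lefschetz standard conjecture holds over every algebraically closed field of characteristic $p$.
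\end{corollary}

\begin{proof}
Every variety in characteristic $p$ is a base change of the generic fiber of such a morphism $\mathcal Y\to T$. The K\"unneth projectors of the fibers define global sections for the morphism $\mathcal Y\times_T\mathcal Y\to T$. They are algebraic on the closed fibers by \cite{KM74}. So the K\"unneth conjecture holds for all varieties in characteristic $p$, and Theorem \ref{main} applies.
\end{proof}

Finally, let $\mathcal Y$ be a smooth projective scheme over $\bZ_p$. Identify the rational crystalline cohomology of its special fiber with the de Rham cohomology of its generic fiber. The $p$-adic variational Hodge conjecture of Fontaine and Messing, as stated in \cite[\S1]{BEK14}, predicts the following: if the class of a codimension $j$ cycle on the special fiber lies in the $j$-th step of the Hodge filtration, then it is the class of a cycle on the generic fiber.

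\begin{corollary}\label{padic}
Assume the $p$-adic variational Hodge conjecture over $\bZ_p$ for all sufficiently large primes $p$. Then all the statements of Theorem \ref{intro2} and the conclusions of Corollary \ref{hodge} hold.
\end{corollary}

\begin{proof}
It suffices to prove $C(Y)$ for every complex variety $Y$. Choose a smooth projective model of $Y$ over a finitely generated subring of $\bC$. By a theorem of Cassels \cite{Cas76}, this ring embeds in $\bZ_p$ for infinitely many $p$. Choose such a $p$, large enough, and let $\mathcal Y$ be the resulting scheme over $\bZ_p$.

The K\"unneth components of the diagonal in the de Rham cohomology of $(\mathcal Y\times\mathcal Y)_{\bQ_p}$ lie in step $\dim Y$ of the Hodge filtration. They correspond to the crystalline K\"unneth components, which are algebraic by \cite{KM74}. By assumption they are algebraic on the generic fiber. The given embedding of the subring in $\bC$ extends to an embedding $\bQ_p\hookrightarrow\bC$, under which the generic fiber becomes $Y$. The comparison between de Rham and singular cohomology now gives $C(Y)$.
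\end{proof}

\begin{thebibliography}{BEK14}

\bibitem[ACLS]{ACLS} G. Ancona, M. Cavicchi, R. Laterveer and G. Sacc\`a, \emph{Relative and absolute Lefschetz standard conjectures for some Lagrangian fibrations}, arXiv:2304.00978.

\bibitem[And96]{And96} Y. Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES \textbf{83} (1996), 5--49.

\bibitem[Ayo17]{Ayo17} J. Ayoub, \emph{Motives and algebraic cycles: a selection of conjectures and open questions}, in: Hodge theory and $L^2$-analysis, International Press, 2017.

\bibitem[Bei12]{Bei12} A. Beilinson, \emph{Remarks on Grothendieck's standard conjectures}, in: Regulators, Contemp. Math. \textbf{571}, Amer. Math. Soc., 2012.

\bibitem[BEK14]{BEK14} S. Bloch, H. Esnault and M. Kerz, \emph{$p$-adic deformation of algebraic cycle classes}, Invent. Math. \textbf{195} (2014), 673--722.

\bibitem[Bor91]{Bor91} A. Borel, \emph{Linear algebraic groups}, 2nd ed., Springer, 1991.

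\bibitem[Bou75]{Bou} N. Bourbaki, \emph{Groupes et alg\`ebres de Lie, Chapitres VII et VIII}, Hermann, 1975.

\bibitem[Cas76]{Cas76} J. W. S. Cassels, \emph{An embedding theorem for fields}, Bull. Austral. Math. Soc. \textbf{14} (1976), 193--198.

\bibitem[CM13]{CM13} F. Charles and E. Markman, \emph{The standard conjectures for holomorphic symplectic varieties deformation equivalent to Hilbert schemes of K3 surfaces}, Compos. Math. \textbf{149} (2013), 481--494.

\bibitem[Del80]{Del80} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem[FFZ21]{FFZ21} S. Floccari, L. Fu and Z. Zhang, \emph{On the motive of O'Grady's ten-dimensional hyper-K\"ahler varieties}, Commun. Contemp. Math. \textbf{23} (2021).

\bibitem[FLV19]{FLV19} L. Fu, R. Laterveer and Ch. Vial, \emph{The generalized Franchetta conjecture for some hyper-K\"ahler varieties}, J. Math. Pures Appl. \textbf{130} (2019), 1--35.

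\bibitem[Gro61]{Gro61} A. Grothendieck, \emph{Techniques de construction et th\'eor\`emes d'existence en g\'eom\'etrie alg\'ebrique IV: les sch\'emas de Hilbert}, S\'eminaire Bourbaki, exp. 221, 1961.

\bibitem[Gro69]{Gro69} A. Grothendieck, \emph{Standard conjectures on algebraic cycles}, in: Algebraic Geometry (Bombay, 1968), Oxford Univ. Press, 1969, 193--199.

\bibitem[HS26]{HS26} M. Hartlieb and S. Shah, \emph{Equivalences via twisted hyperholomorphic sheaves from transverse Lagrangian fibrations}, arXiv:2608.13403.

\bibitem[Jan92]{Jan92} U. Jannsen, \emph{Motives, numerical equivalence, and semi-simplicity}, Invent. Math. \textbf{107} (1992), 447--452.

\bibitem[KM74]{KM74} N. Katz and W. Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. \textbf{23} (1974), 73--77.

\bibitem[Kle68]{Kle68} S. Kleiman, \emph{Algebraic cycles and the Weil conjectures}, in: Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968, 359--386.

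\bibitem[Kle94]{Kle94} S. Kleiman, \emph{The standard conjectures}, in: Motives, Proc. Sympos. Pure Math. \textbf{55}, Part 1, Amer. Math. Soc., 1994, 3--20.

\bibitem[Mor19]{Mor19} M. Morrow, \emph{A variational Tate conjecture in crystalline cohomology}, J. Eur. Math. Soc. \textbf{21} (2019), 3467--3511.

\bibitem[Mur93]{Mur93} J. Murre, \emph{On a conjectural filtration on the Chow groups of an algebraic variety I}, Indag. Math. \textbf{4} (1993), 177--188.

\bibitem[Smi97]{Smi97} O. Smirnov, \emph{Graded associative algebras and Grothendieck standard conjectures}, Invent. Math. \textbf{128} (1997), 201--206.

\bibitem[Voi13]{Voi13} C. Voisin, \emph{The generalized Hodge and Bloch conjectures are equivalent for general complete intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{46} (2013), 449--475.

\bibitem[Voi22]{Voi22} C. Voisin, \emph{On the Lefschetz standard conjecture for Lagrangian covered hyper-K\"ahler varieties}, Adv. Math. \textbf{396} (2022); arXiv:2007.11872.

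\end{thebibliography}

\end{document}
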